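\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\B{\mathbf{B}}
\def\E{\mathcal{E}}
\def\Fc{\mathcal{F}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\Ol{\mathcal{O}}
\def\T{\mathcal{T}}
\def\ga{\mathfrak{a}}
\def\gc{\mathfrak{c}}
\def\g{\mathfrak{g}}
\def\gh{\mathfrak{h}}
\def\gp{\mathfrak{p}}
\def\Ad{\mathrm{Ad}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Lie{\mathrm{Lie}\,}
\def\Sht{\mathrm{Sht}}
\def\Spa{\mathrm{Spa}\,}
\def\Spec{\mathrm{Spec}\,}
\def\rk{\mathrm{rk}}
\def\lan{\langle}
\def\ran{\rangle}
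\def\ov{\overline}
\def\wt{\widetilde}
\def\vp{\varphi}
\def\ve{\varepsilon}

\begin{document}

\title{On the perfectoid locus of moduli spaces of local shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rapoport-Zink spaces, shtukas, perfectoid spaces, Fargues-Fontaine curve}

\begin{abstract}
Shen proved that Rapoport-Zink spaces of unramified abelian type become perfectoid at infinite level, and left open the case of general local shtuka data. We attach to every local shtuka datum $(G,[b],\{\mu\})$ an explicit rational number $s$. If $s\leq 1$, the moduli space of local shtukas at infinite level has a dense open subspace which is perfectoid. If $s>1$, none of its non-empty open subspaces is perfectoid. For $G$ simple and $b$ basic, the condition $s\leq1$ reads $\lan 2\rho,\mu\ran\leq\dim G$. The proof combines a Jacobian criterion for perfectoidness with a computation of the largest slope of the tangent bundle at a general point.
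\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The towers of rigid analytic spaces constructed by Rapoport and Zink \cite{RZ} become perfectoid in the limit. This was proved by Scholze and Weinstein \cite{SW13} in the EL and PEL cases, and by Kim \cite{Kim} for unramified data of Hodge type. These towers are now special cases of Scholze's moduli spaces of local shtukas \cite{SW20}. The latter are diamonds attached to any local shtuka datum $(G,[b],\{\mu\})$, where\footnote{We use the signs of \cite{SW20}. The class $\{\mu\}$ of \cite{Shen} is our $\{\mu^{-1}\}$.}
\begin{itemize}
\item $G\neq1$ is a connected reductive group over $\Q_p$,
\item $\{\mu\}$ is a conjugacy class of cocharacters of $G_{\ov{\Q}_p}$, not necessarily minuscule,
\item $[b]\in B(G,\mu^{-1})$.
\end{itemize}

For $p>2$ and an unramified local Shimura datum of abelian type, the main theorem of Shen (\cite{Shen} Theorem 1.1) provides two further structures: a formal model at hyperspecial level, and a preperfectoid space at infinite level. He remarks that neither was known for general local Shimura data or local shtuka data. The formal models have since been constructed at parahoric level in the abelian type case by Pappas and Rapoport \cite{PR}. This paper is about the second structure.

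Let $L=W(\ov{\mathbb F}_p)[1/p]$ and let $C$ be a complete algebraically closed extension of $\ov L$. Put
\[\M=\Sht(G,b,\mu)_\infty\times\mathrm{Spd}\,C.\]
The \emph{perfectoid locus} of $\M$ is its largest open subdiamond which is a perfectoid space. We will decide for each individual datum whether this locus is empty, and show that otherwise it is dense.

The answer is group theoretic. Let $\nu=-\nu_b$ be the opposite of the Newton cocharacter of $b\in G(L)$. Let $P\subset G_L$ be the parabolic subgroup whose Lie algebra is the sum of the non-negative weight spaces of $\nu$. Choose a maximal torus and a Borel subgroup $T\subset B\subset P_{\ov L}$ such that $\nu$ factors through $T$, and take $\mu\in X_*(T)$ dominant. Let $\mathcal H$ be the set of connected closed subgroups $1\neq H\subset G_L$ which are normalized by $P$ and satisfy $b\sigma(H)b^{-1}=H$. Write $\Phi_H$ for the set of roots of $T$ in $\Lie H_{\ov L}$, and set
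\begin{equation}\label{E:s}
s(G,b,\mu)=\max_{H\in\mathcal H}\ \frac{1}{\dim H}\sum_{\alpha\in\Phi_H}\Big(\lan\alpha,\nu\ran+\max\big(0,-\lan\alpha,\mu\ran\big)\Big).
\end{equation}

\begin{theorem}\label{T:main}
Let $p$ be any prime and $(G,[b],\{\mu\})$ any local shtuka datum.
\begin{enumerate}
\item If $s(G,b,\mu)\leq 1$, the perfectoid locus is dense in $\M$.
\item If $s(G,b,\mu)>1$, the perfectoid locus is empty.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:basic}
Assume that $b$ is basic. Let $G_i$ be the $\Q_p$-simple factors of $G^{ad}$, and $2\rho_i$ the sum of the positive roots of $G_i$. The perfectoid locus is dense if
\[\lan 2\rho_i,\mu\ran\leq\dim G_i\quad\text{for all }i,\]
and it is empty otherwise.
\end{corollary}

For example, let $G=\GL_n$ with $n\geq2$, let $\mu=(d,0,\dots,0)$ with $d\geq 0$, and let $b$ be basic. The evident embedding of $\M$ into a Banach-Colmez space shows that $\M$ is perfectoid for $d\leq n$. The corollary shows that the exact range for a non-empty perfectoid locus is $d\leq n+1$.

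The dense open subspace in Theorem \ref{T:main} (1) can be described. Let $\M^\circ\subset\M$ be the open subspace of shtukas of type exactly $\mu$. A geometric point $g$ of $\M^\circ$ has a tangent bundle $\T_g$, which is a vector bundle of rank $\dim G$ and degree $\lan2\rho,\mu\ran$ on the Fargues-Fontaine curve; see \eqref{E:tangent}.

\begin{theorem}\label{T:locus}
\begin{enumerate}
\item The perfectoid locus contains every point $g$ of $\M^\circ$ at which all slopes of $\T_g$ are at most $1$.
\item On a dense open subset of $\M^\circ$, the largest slope of $\T_g$ is $s(G,b,\mu)$.
\end{enumerate}
\end{theorem}

If $\mu$ is minuscule, the condition in (1) holds at every point of $\M$. So the representability of $\M$ which follows from Shen's theorem needs none of the hypotheses ``unramified'', ``abelian type'' and ``$p>2$''. The condition also holds on all of $\M^\circ$ for some data attached to $G_2$, $F_4$ and $E_8$; see Corollary \ref{C:everywhere}.

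In general ``dense'' cannot be replaced by ``all of $\M$'' in Theorem \ref{T:main} (1), see Example \ref{Ex:notall}, and we do not determine the complement of the perfectoid locus. We also treat only representability over $C$, and not the finer relation $\M_\infty\sim\varprojlim_K\M_K$ which Shen obtains in his case.

The proof is based on the following observations. The space $\M^\circ$ is open in the space of sections of an affine scheme over the curve, so it is locally defined by a non-linear Frobenius equation. If the linear part is $w=p^{-1}\vp(w)$, the equation can be solved with Witt vectors of an \emph{imperfect} ring, because $p\vp^{-1}$ is the Verschiebung. This gives charts whose transition functions are rigid analytic over $C^\flat$. A space with tangent slopes $\leq 1$ embeds into one with slope $1$, and is therefore perfectoid. A space with tangent slopes $>1$ is locally a quotient of one with slope $1$ by a power of $\Z_p$, and Tate traces show that it has too few functions. Finally, where the Harder-Narasimhan polygon of $\T_g$ is locally constant, the first step of the filtration turns out to be tangent to the orbits of a group $H\in\mathcal H$. Thus at a general point, either the first case applies to $\M$ or the second applies to such an orbit.

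Several ingredients come from earlier work. Spaces of sections are the subject of the Jacobian criterion for cohomological smoothness of Fargues and Scholze (\cite{FS} IV.4), which Ivanov and Weinstein \cite{IW} applied to Rapoport-Zink spaces. The bundle $\T_g$ is Howe's $\E_{\max}$ (\cite{Ho1,Ho2}). The idea that tangent data should detect perfectoidness appears in a conjecture of Rodr\'iguez Camargo \cite{RC} and in the work of Bellovin, Cai and Howe \cite{BCH}. He \cite{He} proved a stalkwise form of one direction of that conjecture. Qiu and Yu \cite{QY} showed that the other direction fails at special points, but holds generically on curves. Yi \cite{Yi} found the exact perfectoid range for Grassmannians of Banach-Colmez spaces, and Partofard \cite{Pa} treats proper global Shimura varieties at large primes. Lemma \ref{L:decomp} is a variant of the decompletion of Berger and Rozensztajn \cite{BR}. Banach analytic calculus on $C$-points is used by Howe and Li \cite{HL}. The use of slopes to prove integrability goes back to Miyaoka \cite{Mi}.

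The article is organized as follows. In section 2 we solve the Frobenius equations. In section 3 we prove a sufficient condition and an obstruction for a space of sections to be perfectoid. In section 4 we study the bundles $\T_g$. Section 5 contains the proofs of the results above and some examples.

\section{Non-linear Frobenius equations}

In this section and the next, $F$ is a complete algebraically closed non-archimedean field of characteristic $p$. We fix $\varpi\in F$ and normalize the absolute value so that $|\varpi|=1/p$. The letter $K$ denotes a complete algebraically closed extension of $F$. For a rigid space $U$ over $F$, we write $U^\diamond$ for its completed perfection.

\subsection{Period rings and vector bundles}
Let $R$ be a perfectoid $F$-algebra with its spectral norm. On $W(R^\circ)[1/p[\varpi]]$ put
\[\Big\|\sum p^n[a_n]\Big\|_r=\sup_n p^{-n}|a_n|^r.\]
Let $\B_I(R)$ and $\B_J(R)$ be the completions for $\max(\|\cdot\|_1,\|\cdot\|_p)$ and $\|\cdot\|_1$ respectively. We write $\|\cdot\|$ for both norms. These are the rings of functions on the annuli $I=[1,p]$ and $J=[1,1]$ of the space $Y_R$. The norm of an element is the maximum of the norms of its values on the Berkovich spectrum of $R$, and these vary continuously.

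Restriction and Frobenius $\vp$ are norm decreasing maps $\B_I(R)\to\B_J(R)$, along which the curve $X_R=Y_R/\vp^\Z$ is glued. A vector bundle which is free over $\B_I(R)$ is given by a gluing matrix $A\in\GL_h(\B_J(R))$, and its cohomology is that of
\[1-A\vp:\B_I(R)^h\longrightarrow\B_J(R)^h.\]
The bundle $\Ol(n)$ corresponds to $A=p^{-n}$. We identify vector bundles on the adic and the schematic curve.

We will use the following facts from \cite{FF}, \cite{KL} and \cite{FS} II.2--II.3.
\begin{itemize}
\item The ring $\B_I(K)$ is a principal ideal domain. Every vector bundle on $X_K$ is a direct sum of stable bundles $\Ol(\lambda)$, and slopes add under tensor products.
\item If $\lambda<0$, then $\Ol(\lambda)$ has $H^0=0$ and $H^1\neq 0$. If $\lambda\geq0$, it has $H^1=0$. Moreover $H^0(\Ol)=\Q_p$.
\item A bundle $\E$ on $X_K$ with slopes $\geq0$ has a presentation $0\to\Ol(-1)^{\deg\E}\to\Ol^{\rk\E+\deg\E}\to\E\to0$ (\cite{FS} II.3.1). In particular it is globally generated.
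\item In families the Harder-Narasimhan polygon is upper semicontinuous. Where it is constant, the Harder-Narasimhan filtration is a filtration by subbundles (\cite{FS} II.2.19).
\item The map
\[\ell:R^{\circ\circ}\longrightarrow H^0(X_R,\Ol(1)),\qquad \ell(\xi)=\sum_{j\in\Z}p^j[\xi^{1/p^j}],\]
is bijective, and $\ell(\xi)+\ell(\eta)=\ell(\xi\oplus\eta)$ (\cite{FS} II.2.2). Here $\oplus$ is the formal group law over $\mathbb F_p$ which the Artin-Hasse exponential $E$ identifies with the multiplicative one.
\end{itemize}

\begin{lemma}\label{L:split}
Let $\N$ be a vector bundle on $X_K$ with negative slopes.
\begin{enumerate}
\item Let $0\to\N\to\E\to\T\to0$ be exact, where $\T$ has slopes $\geq0$. If every global section of $\T$ lifts to $\E$, the sequence splits.
\item Let $k\geq0$ and $0\neq e\in H^1(X_K,\N(-k))$. There is $\beta\in H^0(X_F,\Ol(k))$ with $\beta e\neq0$ in $H^1(X_K,\N)$.
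\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\E'\subset\E$ be the part of slopes $\geq0$, and put $\N'=\E'\cap\N$. The map $\E'\to\T$ is surjective on global sections, hence surjective, and so $H^1(\N')=0$. As $\N'$ has negative slopes, $\N'=0$.

(2) By induction we may assume $k=1$. View $e$ as an extension $\E$ of $\Ol(1)$ by $\N$, and define $\E'$ and $\N'$ as before. If all $\beta e$ vanish, then $H^0(\E')$ is infinite dimensional over $\Q_p$. Hence $1\leq\deg\E'\leq1+\deg\N'$. This forces $\N'=0$ and $\E'\simeq\Ol(1)$, so $e=0$.
\end{proof}

\subsection{Witt vectors of imperfect rings}
Put $\delta(\rho)=\sup_{j\geq0}p^{-j}\rho^{1/p^j}$ for $\rho\geq 0$. This function is continuous and strictly increasing, and
\[\delta(1/p)=1/p,\qquad \delta(c\rho)\leq c\,\delta(\rho)\ \ (c\geq1),\qquad\delta(\rho^p)=\delta(\rho)/p\ \ (\rho\leq1/p).\]
We always have $\|\ell(\xi)\|\geq|\xi|$. Since $|\xi\ominus\xi'|=|\xi-\xi'|$, we also have
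\[\|\ell(\xi)-\ell(\xi')\|=\delta(|\xi-\xi'|)\qquad\text{for }|\xi|,|\xi'|\leq1/p.\]

Let $A\subset R^\circ$ be an $\Ol_F$-subalgebra, not necessarily perfect. Then $W(A)\subset W(R^\circ)$ consists of the sums $\sum_{j\geq0}p^j[a_j^{1/p^j}]$ with $a_j\in A$. It is stable under $\vp$ and under $V=p\vp^{-1}$. Put $\tau=[\varpi]/p$ and $\tau'=p/[\varpi^{1/p}]$, and define subrings of $\B_I(R)$ and $\B_J(R)$ by
\[\Lambda_I(A)=\Big\{\sum_{k\geq0}p^kf_k\ \Big|\ f_k\in W(A)[\tau,\tau']\Big\},\qquad
\Lambda_J(A)=\Big\{\sum_{k\geq0}p^kf_k\ \Big|\ f_k\in W(A)[\tau^{\pm1}]\Big\}.\]
They are $p$-adically complete and lie in the unit balls. Restriction and $\vp$ map $\Lambda_I(A)$ to $\Lambda_J(A)$. A term $p^n[a]$ of norm at most $1$ is a power of $\tau$ or $\tau'$ (resp.\ of $\tau^{\pm 1}$) times $[a']$, where $a'\in Fa$ and $|a'|\leq1$. In particular $\Lambda_I(R^\circ)$ and $\Lambda_J(R^\circ)$ are the full unit balls. Write $\partial=1-p^{-1}\vp$.

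\begin{lemma}\label{L:Lambda}
\begin{enumerate}
\item We have $\Lambda_J(A)\subset\partial\Lambda_I(A)$.
\item Let $\alpha,\alpha':R\to R'$ be maps of perfectoid $F$-algebras with $|\alpha(a)-\alpha'(a)|\leq\rho$ for all $a\in A$. Then $\|\alpha(f)-\alpha'(f)\|\leq\delta(\rho)$ for all $f\in\Lambda_I(A)$.
\item Let $b=(b_1,\dots,b_q)$ be the coordinates of the closed unit polydisc. Let $f$ be a polynomial in the $[b_i]$ with coefficients in $\B_*(F)$, where $*\in\{I,J\}$. Suppose that $\|f(b^0)\|<1$ for some $b^0\in K^q$ with $|b^0|<1$. Then there are $g_1,\dots,g_k\in F[b]$ with $|g_i(b^0)|<1$ such that
\[f\in\Lambda_*\big((A^\circ)^{1/p^j}\big)\quad\text{for all large }j,\]
where now $\Spa A$ is the rational subset $\{|g_i|\leq1\}$ of the polydisc.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to treat $f=a\tau^{\pm n}$ with $a\in W(A)$. If $f=a\tau^n$ with $n>0$, a preimage is
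\[\sum_{k\geq0}p^{-k}\vp^k(f)=\sum_{k\geq0}p^{np^k-n-k}\vp^k(a)\tau^{np^k}.\]
If $f=a\tau^{-n}$ with $n\geq0$, a preimage is
\[-\sum_{k\geq1}p^k\vp^{-k}(f)=-\tau'^{\,n}\sum_{k\geq1}V^k(a)\,[\varpi^{n/p-n/p^k}].\]
The last sum lies in $W(A)$, which is complete for the ideals $V^kW(A)$.

(2) For $f\in W(A)$, the Witt components of $\alpha(f)-\alpha'(f)$ have norm at most $\rho$. The general case follows, as $\alpha$ and $\alpha'$ fix $\tau$ and $\tau'$.

(3) After changing the coefficients by elements of norm $<1$, we can write
\[f=(p[\varpi])^{-c}\sum_{n\geq0}p^n[f_n^{1/p^n}],\qquad f_n\in\Ol_F[b].\]
For $j$ large, the part with $n\geq j$ lies in $\Lambda_*(\Ol_F[b]^{1/p^j})$. Each of the finitely many other terms has norm $<1$ at $b^0$. So it has norm $\leq1$ on a rational subset of the stated form, and there it lies in $\Lambda_*((A^\circ)^{1/p^j})$.
\end{proof}

\subsection{Charts}
We write $\Lambda\lan Y\ran$ for the ring of power series in $Y=(Y_1,\dots,Y_h)$ whose coefficients tend to $0$ $p$-adically in $\Lambda$. The operations $\ell$ and $\oplus$ are applied to vectors componentwise.

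\begin{proposition}\label{P:chart}
Let $A\subset R^\circ$ be an $\Ol_F$-subalgebra and $N\in p^2\Lambda_J(A)\lan Y\ran^h$. There is an element $\ve\in p^2\Lambda_I(A[\xi_1/\varpi,\dots,\xi_h/\varpi])^h$, over the perfectoid polydisc of radius $1/p$ over $R$, with the following property. For every perfectoid $R$-algebra $R'$, the map $\xi\mapsto w(\xi)=\ell(\xi)+\ve(\xi)$ is a bijection
\[\{\xi\in R'^{\,h}\mid|\xi|\leq1/p\}\longrightarrow\{w\in\B_I(R')^h\mid\|w\|\leq1/p,\ \partial w=N(\vp w)\}.\]
Moreover
\begin{equation}\label{E:lip}
\|\ve(\xi)-\ve(\xi')\|\leq p^{-1}\delta(|\xi-\xi'|),\qquad\|w(\xi)-w(\xi')\|=\delta(|\xi-\xi'|).
\end{equation}
\end{proposition}
\begin{proof}
Write $\Lambda_*=\Lambda_*(A[\xi/\varpi])$. We have
\[\ell(\xi_i)=\sum_{j\geq0}V^j[\xi_i]+\sum_{j\geq1}p^{p^j-j}\tau^{p^j}[\xi_i/\varpi]^{p^j}\in\Lambda_I.\]
We solve $\partial\ve=N(\vp(\ell(\xi)+\ve))$ by successive approximation, starting from $\ve=0$. An error in $p^k\Lambda_J^h$ is removed by a correction in $p^k\Lambda_I^h$, by Lemma \ref{L:Lambda} (1), and the new error lies in $p^{k+2}\Lambda_J^h$. This produces $\ve$. Lemma \ref{L:Lambda} (2) with $\rho=p|\xi-\xi'|$ gives the first formula of \eqref{E:lip}. The second formula and injectivity follow.

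For surjectivity, let $w$ be a solution, take any $\xi$, and put $d=w-w(\xi)$. Then $\|\partial d\|\leq p^{-2}\|d\|$. By Lemma \ref{L:Lambda} (1) for $R'^\circ$, there is $d'$ with $\partial d'=\partial d$ and $\|d'\|\leq p^{-1}\|d\|$. Hence $d-d'=\ell(\eta)$, with $|\eta|\leq1/p$ and $\delta(|\eta|)=\|d\|$. By \eqref{E:lip},
\[\|w-w(\xi\oplus\eta)\|=\|d'+\ve(\xi)-\ve(\xi\oplus\eta)\|\leq p^{-1}\|d\|.\]
Iterating, we get a sequence converging to a preimage of $w$.
\end{proof}

\subsection{Decompletion}
Let $\Spa A$ be an affinoid open subset of the affine space over $F$ with coordinates $x_1,\dots,x_n$, and let $\wt A$ be the completed perfection of $A$. The $A$-module $A^{1/p}$ is free on the monomials $x^{a/p}$ with $0\leq a_i<p$. The coefficient of $1$ is a projection $A^{1/p}\to A$, of norm $c$ say. Its Frobenius conjugate $A^{1/p^{k+1}}\to A^{1/p^k}$ has norm $c^{1/p^k}$. The composites therefore extend to uniformly bounded projections
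\[\mathrm{pr}_k:\wt A\longrightarrow A^{1/p^k},\]
the Tate traces. They commute with restriction to smaller affinoids, and $\mathrm{pr}_k(f)\to f$ for every $f\in\wt A$.

\begin{lemma}\label{L:decomp}
Let $\Omega$ be open in an affine space over $F$, and let $f\in\Ol(\Omega^\diamond)$. Assume that every $F$-point has a polydisc neighborhood on whose $F$-points $|f(a)-f(a')|\leq|a-a'|$. Then $f\in\Ol(\Omega)$.
\end{lemma}
\begin{proof}
On such a polydisc, write $f=\sum c_iv^i$ with $i\in\Z[1/p]^n_{\geq0}$. The function $f(v_1+y,v_2,\dots,v_n)-f(v)$ has Gauss norm at most $\rho$ on $\{|y|\leq\rho\}$. Letting $\rho\to0$, we see that its coefficient of $y^{1/p^j}v^iv_1^{-1/p^j}$ vanishes for $j\geq1$. This coefficient is $c_i$ times the digit of $p^{-j}$ in the $p$-adic expansion of $i_1$. The same holds for the other variables, so only integral exponents occur. Thus, on any affinoid open subset, $f-\mathrm{pr}_0(f)$ vanishes at all $F$-points, and so it is zero.
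\end{proof}

\section{Spaces of sections over the Fargues-Fontaine curve}

In this section we relate perfectoidness of a space of sections to the slopes of its tangent bundles. Let $X=X_F$ be the schematic curve.

\subsection{Sections and local coordinates}\label{S:coord}
Let $Z\to X$ be an affine morphism of finite type, and let $\M_Z$ be the functor $\Spa(R,R^+)\mapsto\mathrm{Hom}_X(X_R,Z)$. As $\Ol(1)$ is ample, we can embed $Z$ into the total space of a bundle $\Fc=\bigoplus_i\Ol(n_i)$ with $n_i\geq1$, as the zero locus of a polynomial map $f:\Fc\to\Ol(m)^r$ with $m\geq2$. Put $\Delta=\mathrm{diag}(p^{-n_i})$. Then
\begin{equation}\label{E:MZ}
\M_Z(R,R^+)=\{z\in\B_I(R)^{\rk\Fc}\mid f(z)=0,\ z=\Delta\vp(z)\}.
\end{equation}
So $\M_Z$ is closed in a Banach-Colmez space. It is a locally spatial diamond, partially proper over $F$. The \emph{tangent bundle} at $z\in\M_Z(K)$ is the vector bundle
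\[\T_z=(z^*\Omega_{Z/X})^\vee=\ker\big(df(z):\Fc\to\Ol(m)^r\big)\]
on $X_K$. A sequence in $\M_Z(R)$ which converges in norm defines a point with values in $C^0(\mathbb N\cup\{\infty\},R)$. Hence, if its limit factors through an open subset of $\M_Z$, so do almost all of its terms.

Suppose that $Z$ is smooth over $X$ along $z\in\M_Z(F)$. Over $\B_I(F)$ the conormal module of $z$ is free. Choose functions $w_1,\dots,w_h$ vanishing on $z$ which give a basis of it. By the implicit function theorem, the points of $Z$ close to $z$, with values in any Banach $\B_I(F)$-algebra, are given by convergent power series in $w$. Over $\B_J(F)$ we get two such parametrizations, by restriction and by $\vp$. Comparing them, we see that the points of $\M_Z(R)$ close to $z$ are the small solutions $w\in\B_I(R)^h$ of an equation
\begin{equation}\label{E:local}
w=\Phi(\vp w),\qquad\Phi(Y)=AY+N(Y).
\end{equation}
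Here $N$ is a power series of order $\geq2$ over $\B_J(F)$, convergent near $0$. The tangent bundle at $w$ has gluing matrix $d\Phi(\vp w)$. In particular $\T_z$ has gluing matrix $A$.

\subsection{Slopes at most one}
In the following theorem $Z$ need not be smooth, and the point need not be defined over $F$.

\begin{theorem}\label{T:jac}
Let $x$ be a rank one point of $\M_Z$ at which all slopes of the tangent bundle are at most $1$. Then the closure of $x$ has an affinoid perfectoid open neighborhood.
\end{theorem}
\begin{proof}
A diamond has a quasi-pro-\'etale cover by a perfectoid space (\cite{Sch} section 11). So we may represent $x$ by a map $\Spa K\to\M_Z$ such that $\Spa K\times_{\M_Z}\Spa K$ is pro-\'etale over $\Spa K$.

\medskip
\emph{Step 1. Reduction to the case where $df(x)$ is surjective with kernel $\Ol(1)^h$.}
Given $k\geq1$ and a map $\beta:\Ol(k)\to\Ol(m)^r$ over $X$, we may replace $\Fc$ by $\Fc\oplus\Ol(k)$, $f(z)$ by $f(z)+\beta z'$, and $x$ by $(x,0)$. Indeed, the old space is the locus $z'=0$ in the new one. This is the locus where $z'$ vanishes at $k+1$ fixed closed points of $X$. On an affinoid perfectoid space each of these conditions is Zariski closed in an untilt, and so defines an affinoid perfectoid space (\cite{Sch} section 5).

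First we add variables with $k=1$ until $df(x)$ is surjective. The new tangent bundle $\T$ is an extension of a subsheaf of some $\Ol(1)^a$ by the old one, so its slopes are still $\leq1$.

Let $\T_1\subset\T$ be the part of slope $1$, and assume that $\ov\T=\T/\T_1$ is not zero. The sequence
\[0\to\ov\T\to\Fc/\T_1\to\Ol(m)^r\to0\]
does not split, since $\Fc$ has slopes $\geq1$. By Lemma \ref{L:split} (2), its pullback along some $\beta:\Ol(2)\to\Ol(m)^r$ defined over $F$ does not split either. Add the corresponding variable. The new tangent bundle modulo $\T_1$ is then a non-split extension of $\Ol(2)$ by $\ov\T$.

This extension has slopes $\leq1$. Indeed, $\deg-\rk$ is at most $-1$ on non-zero subsheaves of $\ov\T$, and at most $1$ on subsheaves of $\Ol(2)$. So a subsheaf with $\deg-\rk\geq1$ would be a splitting. The integer $\rk\T-\deg\T$ has dropped by one. After finitely many steps $\T\simeq\Ol(1)^h$. We write $M$ for the resulting space \eqref{E:MZ}.

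\medskip
\emph{Step 2. A family of charts.}
Let $z^0$ be the vector over $\B_I(K)$ given by $x$. There is an invertible matrix $Q=(e,e')$ over $\B_I(K)$, in which $e$ has $h$ columns, such that
\[df(z^0)Q=(0,1),\qquad\Delta\vp(e)=p^{-1}e.\]
Approximate the entries of $z^0$, $Q$ and $Q^{-1}$ by finite sums $\sum p^n[a_n]$ with $a_n\in K$. The approximations are the values, at a point $b^0\in K^q$ with $|b^0|<1$, of matrices $\wt z$, $\wt Q=(\wt e,\wt e')$ and $\wt Q'$ of polynomials in $[b_1],\dots,[b_q]$.

We apply Lemma \ref{L:Lambda} (3), and replace the $b_i$ by $p$-power roots. Write $\Lambda_*=\Lambda_*(A^\circ)$. Given $l$, we can arrange that $\|\wt z(b^0)-z^0\|\leq p^{-l}$ and that:
\begin{itemize}
\item $\wt z$, $\wt Q$, $\wt Q'$ have entries in $p^{-a}\Lambda_I$, with $a$ independent of $l$;
\item $\wt Q\wt Q'-1$, $f(\wt z)$ and $df(\wt z)\wt Q-(0,1)$ have entries in $p^l\Lambda_I$;
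\item $\Delta\vp(\wt z)-\wt z$ and $\Delta\vp(\wt e)-p^{-1}\wt e$ have entries in $p^l\Lambda_J$.
\end{itemize}
In particular $\wt Q$ has an inverse with entries in $p^{-a}\Lambda_I$. Take $k$ large and $l=2k$, and introduce coordinates $(w,v)$ by
\[z=\wt z+p^k(\wt ew+\wt e'v).\]
Then $p^{-k}f(z)-v$ is a polynomial in $(w,v)$ with coefficients in $p^{k-a'}\Lambda_I$, with $a'$ independent of $k$. So on the unit ball, over $\B_I(R)$ as well as over $\B_J(R)$, the equation $f(z)=0$ is equivalent to $v=v(w)$ for a series $v(w)\in p^{k-a'}\Lambda_I\lan w\ran^r$.

Let $z$ be such a zero over $\B_I(R)$, with $\|w\|\leq1/p$. As $f$ is defined over $X$, the vector $\Delta\vp(z)$ is a zero of $f$ over $\B_J(R)$. For $k$ large, its coordinates are
\[\big(p^{-1}\vp w+N(\vp w),\ N'(\vp w)\big),\]
where $N$ and $N'$ have entries in $p^2\Lambda_J\lan Y\ran$. These coordinates lie in the unit ball. Hence $z=\Delta\vp(z)$ if and only if $\partial w=N(\vp w)$.

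Let $S\subset\Spa A$ be a partially proper open neighborhood of $b^0$. Let $D$ be the open polydisc of dimension $h$ and radius $1/p$, and put $U=S\times D$. Proposition \ref{P:chart} gives a map $\psi:U^\diamond\to M$ such that $(b,\xi)\mapsto(b,\psi(b,\xi))$ identifies $U^\diamond$ with the open subspace
\[\{\|w\|<1/p,\ \|v\|<1\}\subset S^\diamond\times M.\]
This subspace contains $(b^0,x)$. The projection $S^\diamond\times M\to M$ is open (\cite{Sch} 23.11 and 24.4). So $\psi$ is open, and it is a v-cover of its image.

\medskip
\emph{Step 3. The equivalence relation is rigid analytic.}
By Step 2, the map $((b,\xi),u')\mapsto(b,u')$ identifies $U^\diamond\times_MU^\diamond$ with $\Omega^\diamond$ for an open subset $\Omega\subset S\times U$. In this way $\xi$ becomes a function on $\Omega^\diamond$. It satisfies
\[\ell(\xi)+\ve(b,\xi)=w(b,u'),\]
where $w(b,u')$ is the first block of $p^{-k}\wt Q(b)^{-1}(\psi(u')-\wt z(b))$. The entries of $w(b,u')$ lie in $\Lambda_I(A_1^\circ)[1/p]$, where $\Spa A_1$ is the product of two copies of $\Spa A$ and the closed polydisc of radius $1/p$.

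This affinoid contains a polydisc of fixed radius around each $F$-point. So the elements of $A_1^\circ$ have a common Lipschitz constant. Take two $F$-points of $\Omega$ at a small distance $\rho$, and let $\xi_1,\xi_2$ be the values of $\xi$ at these points. We apply Lemma \ref{L:Lambda} (2) to $w(b,u')$ and to $\ve(\,\cdot\,,\xi_2)$, and use \eqref{E:lip}. This gives a constant $j$ with
\[\delta(|\xi_1-\xi_2|)\leq p^j\delta(\rho)=\delta(\rho^{1/p^j}).\]
By Lemma \ref{L:decomp}, $\xi^{p^j}$ is rigid analytic on $\Omega$.

Now replace the coordinates $b$ of the first factor, and all the coordinates of the second factor, by their $p^{j+1}$-th roots. This does not change the perfections. Call the second factor $U'$. Then $\xi$ is rigid analytic on $\Omega\subset S\times U'$, and $d\xi=0$.

\medskip
\emph{Step 4. Slicing.}
A \emph{slice of codimension $c$} is a subspace
\[W=\{g_1=\dots=g_c=0,\ \rk(\partial g_i/\partial b_j)=c\}\subset S\times D,\qquad g_i\in F[b,\xi].\]
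Then $W^\diamond\times_MU'^{\diamond}$ is the perfection of the subspace of $\Omega$ given by the equations $g_i(b,\xi(b,u'))=0$ and the rank condition. As $d\xi=0$, this subspace is smooth over $U'$ of relative dimension $q-c$. We show by induction that for each $c\leq q$, the point $x$ lies in the image of a slice of codimension $c$. This is clear for $c=0$.

Let $W$ be such a slice, with $c<q$. Since $x$ lifts to $U'(K)$, the fiber of $W$ over $x$ is the perfection of a non-empty smooth rigid subspace of $S_K$ of dimension $q-c$. It contains a closed one-dimensional disc $\mathbb D$ on which some $b_i$ is a coordinate.

We claim that some $g\in F[b,\xi]$ has a zero on $\mathbb D$ without vanishing identically there. Otherwise every $|g|$ is constant on $\mathbb D$. Then a $K$-point $a$ of $\mathbb D$ and the Gauss point $\eta$, with residue field $K'$, have the same image in the space $U$ over $F$. So there are isometric $F$-embeddings $\iota:K'\to K''$ and $\iota':K\to K''$, into a complete algebraically closed field, with $\iota(\eta)=\iota'(a)$ in $U(K'')$. Applying $\psi$, we see that $(\iota|_K,\iota')$ is a point of $\Spa K\times_M\Spa K$. This space is pro-\'etale over $\Spa K$, so $\iota'(K)\subset\iota(K)$. Hence $b_i(\eta)\in K$, which is absurd. The claim follows.

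For all small $c_0,c_1\in F$, the function $g+c_1b_i+c_0$ still has a zero on $\mathbb D$. Choose $c_1$ so that its derivative on $\mathbb D$ is not identically zero. Then choose $c_0$ outside a finite set, so that all its zeros on $\mathbb D$ are simple. As $d\xi=0$, adding this equation gives a slice of codimension $c+1$ which meets the fiber over $x$.

For $c=q$ we get a rigid space $W$, partially proper over $F$, whose image contains $x$ and for which $W^\diamond\times_MU'^{\diamond}\to U'^{\diamond}$ is \'etale. For separated maps, \'etaleness is v-local on the target (\cite{Sch} 10.11). So $\psi:W^\diamond\to M$ is \'etale.

\medskip
\emph{Step 5. Descent.}
Let $y\in W$ be a rank one point over $x$. The fibers of $\psi$ are locally finite. So there is an affinoid open subset $W_1$ which contains the closure of $y$ and no other rank one point over $x$. Its closure $\ov{W}_1$ is proper over $F$, hence over $M$. Every point of $\ov W_1$ over the closure of $x$ is a specialization of $y$, and thus lies in $W_1$. Therefore
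\[M_1=\psi(W_1)\setminus\psi(\ov W_1\setminus W_1)\]
is an open neighborhood of the closure of $x$. Over $M_1$, the space $W_1^\diamond$ is proper and \'etale, hence finite \'etale. After shrinking $M_1$, its degree $d$ is constant.

Let $\wt M\to M_1$ be the $\mathfrak S_d$-torsor of orderings of the fibers, with projections $\pi_1,\dots,\pi_d$ to $W_1^\diamond$. Choose a rational subset $W_2\subset W_1$ which lies over $M_1$ and contains the closure of $y$. Then $\pi_1^{-1}(W_2)$ is finite \'etale over $W_2^\diamond$, so it is affinoid perfectoid. The intersection $\bigcap_i\pi_i^{-1}(W_2)$ is a rational subset $\Spa(R,R^+)$ of it. This subset is $\mathfrak S_d$-stable and contains the preimage of the closure of $x$.

The ring $R^{\mathfrak S_d}$ is closed in $R$ and perfect, hence perfectoid. Since the action is free on geometric points, $R$ is a Galois \'etale algebra over it. So $\Spa(R,R^+)/\mathfrak S_d$ is an affinoid perfectoid open subspace of $M$, and it contains the closure of $x$.
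\end{proof}

\subsection{Slopes greater than one}
By a \emph{function} on a diamond over $F$ we mean a section of the structure sheaf in characteristic $p$. On an affinoid perfectoid space, functions separate $F$-points.

\begin{theorem}\label{T:obstruction}
Assume that $Z$ is smooth along $z\in\M_Z(F)$, and that the slopes of $\T_z$ are all $\geq1$ and not all equal to $1$. Let $\mathcal V$ be an open neighborhood of $z$. Then the functions on $\mathcal V$ do not separate the points of $\mathcal V(F)$.
\end{theorem}
\begin{proof}
The presentation of $\T_z(-1)$ recalled in section 2 gives an exact sequence
\[0\to\Ol^{d-h}\to\Ol(1)^d\xrightarrow{\ q\ }\T_z\to0,\qquad d=\deg\T_z>h=\rk\T_z.\]
In the coordinates of \eqref{E:local}, $q$ is a matrix over $\B_I(F)$ with $A\vp(q)=p^{-1}q$. Let $q'$ be a right inverse of $q$, and consider the equation
\begin{equation}\label{E:lift}
\partial w=p^{-k}q'N\big(p^k\vp(qw)\big),\qquad w\in\B_I(R)^d,\ \|w\|\leq1/p.
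\end{equation}
If $w$ solves \eqref{E:lift}, then $p^kqw$ solves \eqref{E:local}. For $k$ large, Proposition \ref{P:chart} applies over $\Ol_F$. It identifies the solutions with $D^\diamond$, where $D=\Spa A_0$ is the closed polydisc of dimension $d$ and radius $1/p$.

We obtain maps $\psi_k:D^\diamond\to\M_Z$ which converge in norm to the constant map $z$. Fix $k$ such that $\psi=\psi_k$ factors through $\mathcal V$. Two solutions over $F$ have the same image exactly when they differ by an element of $H^0(\ker q)\simeq\Q_p^{d-h}$. By \eqref{E:lip}, the fibers of $\psi$ on $D(F)$ are therefore compact for the norm topology.

Choose $0\neq\gamma_0\in H^0(\ker q)$ with $\|\gamma_0\|\leq1/p$. Translation of $w$ by $\gamma_0$ defines an automorphism $\gamma$ of $D^\diamond$ with $\psi\gamma=\psi$. It is an isometry of $D(F)$, and its orbits are infinite. Put $e(\xi)=\gamma(\xi)\ominus\xi$, so that
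\[\ell(e(\xi))=\gamma_0+\ve(\xi)-\ve(\gamma\xi).\]
By \eqref{E:lip}, $\delta(|e(\xi)-e(\xi')|)\leq p^{-1}\delta(|\xi-\xi'|)$. In other words $|e(\xi)-e(\xi')|\leq|\xi-\xi'|^p$. By Lemma \ref{L:decomp}, the components $e_i$ lie in the subring $A_0^p$ of $p$-th powers.

Use $x_i=E(\xi_i)$ as coordinates on $D$. Then $\gamma^*x_i=x_iE(e_i)$ with $E(e_i)\in A_0^p$. So $\gamma^*$ preserves each summand of $A_0=\bigoplus_{0\leq a_i<p}x^aA_0^p$, and it commutes with the Tate traces for these coordinates.

Let $D_1\subset D$ be the Zariski closure of a $\gamma$-orbit in $D(F)$. Let $f$ be the pullback under $\psi$ of a function on $\mathcal V$. Then $\mathrm{pr}_n(f)^{p^n}\in A_0$ is $\gamma$-invariant, hence constant on $D_1$. Letting $n\to\infty$, we see that $f$ is constant on $D_1(F)$.

If functions separated the points of $\mathcal V(F)$, then $D_1(F)$ would be a closed subset of a fiber of $\psi$, hence compact. But $D_1$ has positive dimension. By Noether normalization $D_1(F)$ maps continuously onto $\Ol_F$, which is not compact.
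\end{proof}

\section{Tangent bundles of moduli spaces of local $G$-shtukas}

We return to the notation of the introduction, and take $F=C^\flat$. Let $\infty\in X$ be the point given by $C$. Its completed local ring is $B^+=B_{dR}^+(C)\supset\ov L$, with uniformizer $t$. Let $\E_b$ be the $G$-bundle attached to $b$, with its natural trivialization over $Y_F$ and over $B^+$. When we consider a geometric point, we enlarge $C$ so that the point is defined over $C$.

\subsection{Shtukas as sections}
By \cite{SW20} Lecture 23, $\M$ parametrizes the isomorphisms $g:\E_1\to\E_b$ away from $\infty$ which are meromorphic and of type $\leq\mu$. The subspace $\M^\circ$ is defined by the condition $g\in G(B^+)\mu(t)G(B^+)$ at geometric points. The period map $g\mapsto gG(B^+)$ makes $\M$ a $G(\Q_p)$-torsor over an open subspace of the Schubert variety $Gr_{\leq\mu}$. In particular it is open. The cell $Gr_\mu$ is dense in $Gr_{\leq\mu}$ by \cite{AGLR}, so $\M^\circ$ is dense in $\M$.

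For an antidominant weight $\lambda$, let $V_\lambda$ be the irreducible representation of $G_{\ov L}$ of lowest weight $\lambda$, and let $\Ol_\lambda\subset\Ol(G_{\ov L})$ be its space of matrix coefficients. The smallest weight of $\mu$ on $V_\lambda$ is $\lan\lambda,\mu\ran$. As in the construction of the Vinberg monoid, put
\[\mathcal A=\bigoplus_\lambda t^{-\lan\lambda,\mu\ran}\,\Ol_\lambda\otimes_{\ov L}B^+.\]
This is a subalgebra of $\Ol(G)\otimes B^+[1/t]$. It is finitely generated, because $\Ol_{\lambda+\lambda'}\subset\Ol_\lambda\Ol_{\lambda'}$. Gluing $\Spec\mathcal A$ to $\mathrm{Isom}(\E_1,\E_b)|_{X\setminus\infty}$ gives a scheme $Z$, affine of finite type over $X$. The group schemes $\mathrm{Aut}(\E_b)$ and $G_X$ act on $Z$, on the left and on the right.

The sections of $Z$ are the modifications whose dominant type $\mu'$ satisfies $\lan\lambda,\mu'\ran\geq\lan\lambda,\mu\ran$ for all $\lambda$, at every geometric point. There are finitely many such $\mu'$, and $\mu$ is maximal among them. Hence $\M^\circ$ is open in $\M_Z$.

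Let $U$ and $U^-$ be the unipotent radicals of $B$ and of the opposite Borel subgroup.

\begin{lemma}\label{L:cell}
The map $(u,\tau,u^-)\mapsto u\tau\mu(t)u^-$ extends to an open immersion $(U\times T\times U^-)_{B^+}\to\Spec\mathcal A$.
\end{lemma}
\begin{proof}
The map embeds $\mathcal A$ into $\Ol(U\times T\times U^-)\otimes B^+$. Let $v_\lambda\in V_\lambda$ be a lowest weight vector and $v_\lambda^*$ the dual weight vector. The element $t^{-\lan\lambda,\mu\ran}\lan v_\lambda^*,gv_\lambda\ran$ of $\mathcal A$ becomes $\lambda(\tau)$. Invert these elements, for $\lambda$ in a finite generating set of the monoid of antidominant weights. The resulting ring contains $\Ol(T)$. It also contains all the functions $\lan v^*,uv_\lambda\ran$ and $\lan v_\lambda^*,u^-v\ran$, which generate $\Ol(U)$ and $\Ol(U^-)$.
\end{proof}

Let $\g=\Lie G$. For a sub-isocrystal $\gh$ of $(\g_L,\Ad(b)\sigma)$, let $\gh_b$ be the associated vector bundle. Thus $\g_b$ is the adjoint bundle of $\E_b$. For $\gp=\Lie P$, the subbundle $\gp_b$ is the part of $\g_b$ of slopes $\geq0$.

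By Lemma \ref{L:cell} and translation, $Z$ is smooth along every geometric point $g$ of $\M^\circ$. Away from $\infty$, the left action identifies $\T_g$ with $\g_b$. At $\mu(t)$, the tangent lattice is
\begin{equation}\label{E:lattice}
(\Lie B)_{B^+}\oplus\Ad(\mu(t))(\Lie U^-)_{B^+}=(\Lie T)_{B^+}\oplus\bigoplus_\alpha t^{\min(0,\lan\alpha,\mu\ran)}\g_{\alpha,B^+}.
\end{equation}
Hence, inside the meromorphic sections of $\g_b$,
\begin{equation}\label{E:tangent}
\T_g=\g_b+\Ad(g)(\g\otimes\Ol).
\end{equation}
This agrees with \cite{Ho2} section 2.2. The bundle $\T_g$ has degree $\lan2\rho,\mu\ran$. Its slopes are $\geq0$, because it contains a trivial bundle of the same rank.

\subsection{Subbundles attached to subgroups}
We say that $g$ is \emph{in general position} if $g\in U(B^+)\mu(t)G(B^+)$. In $Gr_\mu$ this condition defines the preimage of the open $U$-orbit under the Bialynicki-Birula map to the flag variety. That preimage is dense: $G(\Q_p)$ acts continuously on $Gr_\mu$, and its open subgroups are Zariski dense in $G$. So the points in general position form a dense open subset of $\M^\circ$.

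For a $P$-stable sub-isocrystal $\gh\subset\g_L$, let $\Phi_\gh$ be its set of roots, and let $\T_{\gh,g}$ be the saturation of $\gh_b$ in $\T_g$.

\begin{lemma}\label{L:leaf}
Let $g$ be in general position.
\begin{enumerate}
\item We have $\deg\T_{\gh,g}=\sum_{\alpha\in\Phi_\gh}\big(\lan\alpha,\nu\ran+\max(0,-\lan\alpha,\mu\ran)\big)$.
\item The Lie bracket of $\g_b$ induces a map $\bigwedge^2\T_{\gh,g}\to\T_g/\T_{\gh,g}$ without pole at $\infty$.
\item If $\gh=\Lie H$ with $H\in\mathcal H$, there is a closed subscheme $Z_H\subset Z$ containing $g$, smooth along $g$, with tangent bundle $\T_{\gh,g}$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $U$ normalizes $\gh$, $\gp$ and $H$, we may assume in all computations at $\infty$ that $g=\mu(t)$.

(1) We have $\deg\gh_b=\sum_{\alpha\in\Phi_\gh}\lan\alpha,\nu\ran$. The length of $\T_{\gh,g}/\gh_b$ is read off from \eqref{E:lattice}.

(2) Since $\gh$ is $T$-stable, the lattice of $\T_{\gh,g}$ is the sum of its intersections with the two summands on the left of \eqref{E:lattice}. The first summand normalizes $\gh$, and the second is closed under the bracket.

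(3) The group $H$ defines a closed subgroup scheme $H_b\subset\mathrm{Aut}(\E_b)$. Let $Z_H$ be the schematic closure in $Z$ of the orbit $H_b\cdot g$ over $X\setminus\infty$. As $T$ normalizes $H$, we have
\[H\cap UTU^-=(H\cap U)(H\cap T)(H\cap U^-),\]
see \cite{CGP} 2.1.8 and 2.1.11. So in the chart of Lemma \ref{L:cell}, $Z_H$ is the subscheme $(H\cap U)\times(H\cap T)\times(H\cap U^-)$, which is smooth over $B^+$. Its tangent bundle is a subbundle of $\T_g$ which equals $\gh_b$ away from $\infty$.
\end{proof}

\subsection{The largest slope at a general point}
Let $\M^{gen}\subset\M^\circ$ be the open set of points in general position near which the Harder-Narasimhan polygon of $\T_g$ is constant. Only finitely many polygons occur. By semicontinuity, $\M^{gen}$ is dense in $\M^\circ$, hence in $\M$.

\begin{proposition}\label{P:generic}
Let $g$ be a geometric point of $\M^{gen}$. The largest slope of $\T_g$ is $s(G,b,\mu)$. If it is positive, the first step of the Harder-Narasimhan filtration of $\T_g$ is $\T_{\Lie H,g}$ for some $H\in\mathcal H$.
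\end{proposition}
\begin{proof}
Write $\T=\T_g=\T'\oplus\T''$, where $\T'$ is the first step. By Lemma \ref{L:leaf} (1), the slope of $\T'$ is at least $s(G,b,\mu)$. Taking $H=G$ shows that $s(G,b,\mu)\geq0$. So it suffices to prove the second assertion, assuming that $\T'$ has positive slope. Let $\ga=\T'\cap\g_b$. We first show that $[\gp_b,\ga]\subset\ga$, which is clear if $\T''=0$.

\medskip
\emph{Step 1. The derivative of $\T'$ is linear over the curve.}
Choose the coordinates of \eqref{E:local} at $g$ so that $A=\mathrm{diag}(A',A'')$ according to the splitting. Let $v\in H^0(\T)$. As $H^1(\T)=0$, the operator $1-A\vp$ is surjective. The open mapping theorem and successive approximation give solutions $w_n$ of \eqref{E:local} with $p^{-n}w_n\to v$.

Take any such sequence. It defines a family over $\mathbb N\cup\{\infty\}$, whose polygon is constant for large $n$. The first steps form a subbundle in this family. Hence, over $\B_I(F)$, the first step at $w_n$ is the graph of a matrix $u_n$ from $\T'$ to $\T''$, and $u_n\to0$. This graph is compatible with the gluing matrix $d\Phi(\vp w_n)$. Expanding this condition gives
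\begin{equation}\label{E:graph}
\partial_\N(u_n):=u_n-A''\vp(u_n)A'^{-1}=a(\vp w_n)+O\big(\|w_n\|^2+\|w_n\|\|u_n\|\big),
\end{equation}
where $a$ is a fixed $\B_J(F)$-linear map.

The operator $\partial_\N$ computes the cohomology of $\N=\mathcal Hom(\T',\T'')$, which has negative slopes. We claim that $\partial_\N$ is a closed embedding of Banach spaces. Indeed, $\N^\vee$ is globally generated, so $\N$ is a subbundle of some $\Ol^k$. Then $\partial_\N$ is the restriction of the surjective operator $1-\vp$ to a closed subspace. This subspace meets the finite dimensional kernel $\Q_p^k$ trivially, and the claim follows.

Now \eqref{E:graph} shows first that $\|u_n\|=O(\|w_n\|)$. It then shows that $p^{-n}u_n$ converges to a matrix $u(v)$ with $\partial_\N u(v)=a(\vp v)$. The map $a$ is the off-diagonal block of the gluing matrix of an extension of $\T$ by $\N$, and $(u(v),v)$ is the unique global section lifting $v$. So all sections of $\T$ lift. By Lemma \ref{L:split} (1), the extension splits. Therefore $u(v)=\beta(v)$ for a $\B_I(F)$-linear map $\beta$.

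\medskip
\emph{Step 2. The subbundle $\ga$ is stable under $\gp_b$.}
Let $y$ be a classical point of the annulus $I$ which does not lie over $\infty$, with residue field $C_y$. The fiber at $y$ of the first step at $w_n$ is a subspace $\ga_n(y)\subset\g_b(y)$. The frame $\partial/\partial w_i$ is related to a basis of $\g_b(y)$ by a matrix which is analytic in $w_n(y)$. So by Step 1 there is a $C_y$-linear map
\[\Theta:\g_b(y)\longrightarrow\mathrm{Hom}\big(\ga(y),\g_b(y)/\ga(y)\big)\]
with the following property. Whenever $p^{-n}w_n\to v$, we have
\[\ga_n(y)=\ga(y)+p^n\Theta(v(y))+o(|p|^n)\]
in a chart of the Grassmannian.

Apply this to the points $g\exp(p^n\xi)$ with $\xi\in\g$. By \eqref{E:tangent}, the tangent bundle does not change as a sheaf of meromorphic sections of $\g_b$. So $\Theta$ vanishes on the vectors $(\Ad(g)\xi)(y)$. These span $\g_b(y)$, and so $\Theta=0$.

Next apply it to the points $\exp(p^n\xi)g$ with $\xi\in H^0(\g_b)$. Here $\ga_n=\Ad(\exp(p^n\xi))\ga$. Since $\Theta=0$, we get $[\xi(y),\ga(y)]\subset\ga(y)$. These sections $\xi$ generate $\gp_b$, and $y$ was arbitrary. So $[\gp_b,\ga]\subset\ga$.

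\medskip
\emph{Step 3. Construction of $H$.}
Let $\mathcal K$ be the field of meromorphic functions on $Y_F$. As $Y_F$ stays connected over finite extensions of $L$, the field $L$ is algebraically closed in $\mathcal K$. The subbundle $\ga$ gives a subspace $\ga_{\mathcal K}\subset\g\otimes\mathcal K$, stable under $\gp$ and under $\Ad(b)\vp$.

Over $\ov{\mathcal K}$, this subspace is the sum of a subspace of $\Lie T$ and of the root spaces $\g_\alpha$, for $\alpha$ in some set $\Psi$. The space $[\gp,\ga_{\mathcal K}]$ is then spanned by these $\g_\alpha$, together with the coroots $\alpha^\vee$ for which $\alpha\in\Psi$ and $\g_{-\alpha}\subset\gp$. For the latter $\alpha$ we also have $-\alpha\in\Psi$, since $\g_{-\alpha}=[\g_{-\alpha},\alpha^\vee]$. Thus $[\gp,\ga_{\mathcal K}]$ is defined both over $\ov L$ and over $\mathcal K$. It therefore comes from a subspace $\gh\subset\g_L$, which is a $P$-stable sub-isocrystal.

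Let $\gc\subset\g_L$ be the preimage of $(\g_L/\gh)^{\gp}$. Then $\T_{\gh,g}\subset\T'\subset\T_{\gc,g}$, and $\gc$ has the same roots as $\gh$. By Lemma \ref{L:leaf} (1), $\T_{\gc,g}/\T_{\gh,g}$ has degree $0$. So it equals $\gc_b/\gh_b$, which is semistable of slope $0$. As $\T'$ is semistable of positive slope, we get $\T'=\T_{\gh,g}$.

The slope of the semistable bundle $\bigwedge^2\T'$ exceeds all slopes of $\T/\T'$. So the map of Lemma \ref{L:leaf} (2) vanishes, and $\gh$ is a Lie subalgebra. By the description above it is generated by root spaces. Hence it is the Lie algebra of a connected closed subgroup $H$. As we are in characteristic $0$, the properties of $\gh$ show that $H\in\mathcal H$.
\end{proof}

\section{The perfectoid locus}

In this section we prove the results stated in the introduction, and work out some examples.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:locus}]
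The space $\M^\circ$ is open in $\M_Z$, and each of its points is a specialization of a rank one point with the same tangent bundle. So (1) follows from Theorem \ref{T:jac}. Part (2) is Proposition \ref{P:generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
If $s(G,b,\mu)\leq1$, the perfectoid locus contains $\M^{gen}$, by Proposition \ref{P:generic} and Theorem \ref{T:locus} (1). This set is dense in $\M$.

Assume that $s(G,b,\mu)>1$. Suppose that $\mathcal V\subset\M$ is a non-empty affinoid perfectoid open subspace. By density we may shrink it so that $\mathcal V\subset\M^{gen}$. Enlarging $C$ preserves these properties, so we may assume that $\mathcal V$ has an $F$-point $g$. Let $H$ be as in Proposition \ref{P:generic}, and $Z_H$ as in Lemma \ref{L:leaf} (3). Then $Z_H$ is smooth along $g$, and its tangent bundle is semistable of slope $>1$. The map $\M_{Z_H}\to\M_Z$ is injective, so functions separate the $F$-points of the preimage of $\mathcal V$ in $\M_{Z_H}$. This contradicts Theorem \ref{T:obstruction}.
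\end{proof}

\begin{proof}[Proof of Corollary \ref{C:basic}]
Here $\nu$ is central and $P=G_L$. So $\mathcal H$ consists of the non-trivial $\sigma$-stable connected normal subgroups of $G_L$. For each of them, $\Phi_H$ is a union of the root systems of some of the $G_i$. The factor $G_i$ contributes $\lan2\rho_i,\mu\ran$ to the sum in \eqref{E:s}, and $\dim G_i$ to $\dim H$. Hence
\[s(G,b,\mu)=\max_i\frac{\lan2\rho_i,\mu\ran}{\dim G_i},\]
with the value $0$ if $G$ is a torus.
\end{proof}

\subsection{Examples}

\begin{corollary}\label{C:everywhere}
The space $\M^\circ$ is perfectoid in each of the following cases.
\begin{enumerate}
\item The cocharacter $\mu$ is minuscule, so that $\M^\circ=\M$.
\item The group $G$ is split and simple, $b=1$, and $\mu=\theta^\vee$ is the coroot of the highest root.
\end{enumerate}
\end{corollary}
\begin{proof}
We check the condition of Theorem \ref{T:locus} (1). In case (1), \eqref{E:lattice} shows that $\T_g$ is a subsheaf of $\Ad(g)(\g\otimes\Ol(\infty))\simeq\Ol(1)^{\dim G}$.

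In case (2) we have $|\lan\alpha,\mu\ran|\leq1$ for $\alpha\neq\pm\theta$. Both summands of \eqref{E:tangent} are trivial bundles. The quotient of $\T_g$ by either of them is the sum of one copy of $B^+/t^2$ and of a module killed by $t$. Let $x_\theta$ and $x_{-\theta}$ be the coordinates on the fiber $\T_g/t$ attached to $\pm\theta$ in \eqref{E:lattice}.

Suppose that the first step $\T'$ has slope $>1$. Its intersection with either trivial bundle has degree $\leq0$. So its image in either quotient has length $>\rk\T'$, and is not killed by $t$. Hence neither $x_\theta$ nor $x_{-\theta}$ vanishes on $\T'/t$.

On the other hand, the Killing form gives a map $\T_g\otimes\T_g\to\Ol(2\infty)$. The associated quadratic form on $\T_g/t$ is a non-zero multiple of $x_\theta x_{-\theta}$. The map vanishes on $\T'\otimes\T'$, which is semistable of slope $>2$. So the product of two non-zero linear forms vanishes on $\T'/t$, a contradiction.
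\end{proof}

\begin{example}
Let $G$ be of type $E_8$ and $b=1$. The values of $2\rho$ on the fundamental coweights are $92,136,182,270,220,168,114,58$, and $\dim G=248$. So the perfectoid locus is dense for seven of the fundamental coweights, and empty for the remaining one.
\end{example}

\begin{example}
The answer depends on $b$. Let $G$ be split and simple, and let $b=\mu(p)^{-1}$, so that $\nu=\mu$. If $\mu$ is not minuscule, the top weight space of $\mu$ in $\g$ is the Lie algebra of a group in $\mathcal H$. This gives $s(G,b,\mu)\geq\lan\theta,\mu\ran>1$, and the perfectoid locus is empty.
\end{example}

\begin{example}\label{Ex:notall}
Let $G=\SL_n$, $b=1$ and $\mu=(2,0,\dots,0,-2)$. Then $s(G,b,\mu)=4/(n+1)$, so the perfectoid locus is dense for $n\geq3$. For $n=2$, the proof of Theorem \ref{T:main} (2) shows that, after enlarging $C$, functions fail to separate points on any given non-empty open subspace. The space for $\SL_2$ injects into the space for $\SL_n$. So for $n\geq3$ the perfectoid locus misses its image, and is a proper dense open subspace of $\M$.
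\end{example}

\begin{remark}
We do not know whether the condition of Theorem \ref{T:locus} (1) is necessary at the points outside $\M^{gen}$. The example of \cite{QY}, in the parallel setting of Sen theory, suggests that it may not be. For instance, for $G=\GL_2$, $\mu=(3,0)$ and $b$ basic, we have shown that the perfectoid locus is dense, but we do not know whether it is all of $\M$.
\end{remark}

\end{document}
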